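\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\Sph{\mathbb{S}^{d-1}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\renewcommand\l{\lambda}
\newcommand\obst{\mathcal{O}}
\newcommand\cI{\mathcal{I}}
\newcommand\cE{\mathcal{E}}
\newcommand\CI{C^\infty}
\newcommand\Id{\operatorname{Id}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\dist{\operatorname{dist}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Isophasal convex obstacles]{Compactness of isophasal convex obstacles in every even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Obstacles in $\RR^d$ are called \emph{isophasal} when their exterior Dirichlet Laplacians share a scattering phase. Hassell and Zelditch proved that isophasal classes of simply connected planar obstacles are compact. Their method, like that of Osgood, Phillips and Sarnak for drums, rests on invariants that lose control of the geometry in higher dimensions.

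We prove that in every even dimension each isophasal class of smooth convex obstacles is compact in the $\CI$ topology, and that real analyticity of the boundary is constant on the class. No curvature bound is assumed. The same holds in all dimensions for obstacles with the same phase shifts. We show that the phase shifts determine how well the interior eigenfunctions can be approximated by superpositions of plane waves. This bounds all derivatives of the eigenfunctions, and a Liouville theorem turns these bounds into a curvature bound.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The isophasal problem}
Let $\obst\subset\RR^d$ be a smooth bounded obstacle, and let $S(\l)$ be the scattering matrix of the Dirichlet Laplacian on its exterior. The scattering phase
$$
s(\l)=-i\log\det S(\l),\qquad \l>0,
$$
is the exterior counterpart of the eigenvalue counting function of a drum. One would like to know how much freedom is left in $\obst$ once $s$ is given. A basic form of this question is whether a sequence of isophasal obstacles can degenerate.

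In the plane it cannot. For drums, Melrose \cite{Me} bounded all derivatives of the curvature by means of the heat invariants. Osgood, Phillips and Sarnak \cite{OPS} added the determinant of the Laplacian and obtained $\CI$ compactness of isospectral sets. Hassell and Zelditch \cite{HZ} then constructed a determinant for the exterior Laplacian and proved compactness of isophasal sets of simply connected planar obstacles.

\subsection{The difficulty in higher dimensions}
These proofs begin with a first estimate, supplied by an invariant of low order, and then gain derivatives from the higher heat invariants. The first estimate is tied to the dimension. The heat invariant that involves the squared $L^2$ norm of the second fundamental form scales like $(\text{length})^{d-3}$, so for $d>3$ it hardly notices a small region of large curvature. The higher invariants contain terms of either sign, which can be absorbed only after the curvature is under control. The determinant is useful in the plane because of conformal maps.

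The same difficulty limits the known results for other operators. Compactness theorems for isospectral manifolds, such as \cite{An,BPP}, assume geometric bounds. Those for potentials \cite{Do,HW} require low dimension or a priori Sobolev bounds. For Euclidean domains, the survey \cite{DH} records no compactness result above dimension two. We know of no later one for isospectral or isophasal classes in high dimensions, even among convex bodies.

\subsection{Phase shifts and Herglotz waves}
We obtain the first estimate from a different source. When $d$ is even, the scattering phase determines each eigenvalue of $S(\l)$ separately (Lemma~\ref{even}). This is a consequence of the relation between the sheets of the scattering matrix, for which see Christiansen and Hislop \cite{CH} and \cite{Ch}. By the inside--outside duality of Eckmann and Pillet \cite{EP} (see also \cite{LP}), one of these eigenvalues tends to $1$, from a definite side, whenever $\l^2$ increases to an interior Dirichlet eigenvalue.

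Our main observation is that the \emph{speed} of this convergence is a measure of regularity. It records the cost of approximating the interior eigenfunction by a Herglotz wave, that is, a superposition of plane waves. One smooth obstacle in the class gives an upper bound for this cost, and the bound passes to every other member. As in the classical theorems of Jackson and Bernstein (compare \cite{Pl}), a rate of approximation is equivalent to smoothness. We conclude that each eigenfunction is bounded in every $C^k$ norm, uniformly over the class. This is Theorem~\ref{eig}, which is stated in the second section and proved in the third.

\subsection{Compactness of isophasal sets}\label{topology}
A \emph{convex obstacle} will mean a bounded open convex set with $\CI$ boundary. Its curvature may vanish. If it contains the origin, its boundary is $\{\varrho(\omega)\omega:\omega\in\Sph\}$ for a smooth positive function $\varrho$. A sequence of convex obstacles \emph{converges in $\CI$} if, after translations, these radial functions converge in $\CI(\Sph)$ to a positive function. In the fourth section we prove the following (Theorem~\ref{main}).

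\begin{thm*}
Let $d$ be even. The convex obstacles in $\RR^d$ with a given scattering phase form a sequentially compact set in the $\CI$ topology. If one of them has real analytic boundary, then all of them do.
\end{thm*}

The last assertion is an exterior version, in all even dimensions, of a recent theorem of Zhou \cite{Zh} on positively curved plane drums.

Smooth eigenfunctions do not by themselves rule out corners: those of a cube are entire. We therefore rescale a degenerating sequence at a point of maximal curvature. The limit is a smooth, curved, convex domain on which a positive proportion of all polynomials satisfy the Dirichlet condition together with all their iterated Laplacians. We prove that no such domain exists.

The theorem has two limitations. All the obstacles compared are assumed convex, and in odd dimensions we need the individual eigenvalues of $S(\l)$ in place of their product.

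\section{Phase shifts of the exterior operator}
In this section we express $S(\l)$ in terms of layer potentials, recover its eigenvalues from the scattering phase, and state the eigenfunction estimate.

Throughout, $d\ge2$, $\Delta=\sum\pa_j^2$, and $B_r$ is the ball of radius $r$ about the origin. The Dirichlet eigenvalues of $-\Delta$ in $\obst$ are $\l_1^2<\l_2^2\le\cdots$, with real orthonormal eigenfunctions $u_j$ and $u_1>0$. The Herglotz wave with density $g\in L^2(\Sph)$ is
$$
H_\l g(x)=\kappa(\l)\int_{\Sph}e^{i\l x\cdot\omega}g(\omega)\,d\omega,\qquad
\kappa(\l)^2=\tfrac\pi2(2\pi)^{-d}\l^{d-2}.
$$
Let $Eg$ be its restriction to $\pa\obst$. Let $L:H^{-1/2}(\pa\obst)\to H^{1/2}(\pa\obst)$ be the single layer operator of the outgoing fundamental solution
$$
G_\l(x)=\frac i4\Big(\frac{\l}{2\pi|x|}\Big)^{\nu}H^{(1)}_\nu(\l|x|),\qquad \nu=\frac d2-1 .
$$
The constant $\kappa$ is chosen so that $\im L=EE^*$. If $\l>0$ is not one of the $\l_j$, then $L$ is invertible and
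\begin{equation}\label{S}
S(\l)=\Id-2iA(\l),\qquad A=E^*L^{-1}E .
\end{equation}
This is the usual factorization of the far field operator \cite{EP,KG}. The operator $S(\l)$ is unitary. The operator $A(\l)$ has a smooth kernel and is continuous in trace norm for all $\l>0$. Translating $\obst$ conjugates $S(\l)$ by a unitary operator.

\begin{defn}
Two obstacles have \emph{the same phase shifts} if, for every $\l>0$, the eigenvalues of $S(\l)$ other than $1$ are the same for both, counted with multiplicity.
\end{defn}

Equivalently, the two obstacles have the same function
$$
\mathcal D(z,\l)=\det\big(\Id+z(S(\l)-\Id)\big),\qquad z\in\CC,\ \l>0 .
$$

\begin{lemma}\label{even}
If $d$ is even, two obstacles are isophasal if and only if they have the same phase shifts.
\end{lemma}

\begin{proof}
Since $\det S(\l)=\mathcal D(1,\l)$, equal phase shifts give equal scattering phases.

For the converse, note that $L$ is a holomorphic Fredholm family on the Riemann surface of $\log\l$. By \eqref{S}, $\det S$ continues meromorphically to this surface, and isophasal obstacles have the same continuation. Fix $\l>0$ that is not a $\l_j$ for either obstacle, and let $m\ge0$ be an integer. As $\nu$ is an integer,
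$$
H^{(1)}_\nu(te^{im\pi})=(-1)^{m\nu}\big(H^{(1)}_\nu(t)-2mJ_\nu(t)\big),
$$
and hence $L(\l e^{im\pi})=L-2imEE^*$. The operator $\Id-2imA=\Id+m(S-\Id)$ is invertible, because $S$ is unitary and $m\ne\frac12$. Therefore $L(\l e^{im\pi})$ is invertible. Since $\kappa^2$ is even in $\l$, the operator $A(\l e^{im\pi})$ is the conjugate of $(\Id-2imA)^{-1}A$ by the $m$th power of the antipodal map. It follows that
$$
\det S(\l e^{im\pi})=\frac{\mathcal D(m+1,\l)}{\mathcal D(m,\l)} .
$$
As $\mathcal D(0,\l)=1$, the scattering phase determines $\mathcal D(m,\l)$ for all $m\ge0$. Because $S-\Id$ is trace class, $\mathcal D(\cdot,\l)$ is entire of exponential type zero, so by Carlson's theorem it is determined by these values. The excluded $\l$ follow by continuity.
\end{proof}

From now on $d$ may be even or odd. We fix a convex obstacle $\obst_0$ and let $\cI$ be the set of convex obstacles with the same phase shifts as $\obst_0$.

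\begin{thm}\label{eig}
All members of $\cI$ have the same Dirichlet eigenvalues. For each eigenvalue $\mu^2$ and each $k$ there is a constant $C$ such that
$$
\|u\|_{C^k(\overline\obst)}\le C\|u\|_{L^2(\obst)}
$$
for every $\obst\in\cI$ and every Dirichlet eigenfunction $u$ of $\obst$ with eigenvalue $\mu^2$.

If $\pa\obst_0$ is real analytic, there are $\eta>0$ and $C$, independent of $\obst$, such that each such $u$ extends holomorphically to the $\eta$-neighbourhood of $\obst$ in $\CC^d$ and is bounded there by $C\|u\|_{L^2(\obst)}$.
\end{thm}

\section{Proof of the eigenfunction estimate}
The proof has three steps, all of which concern the compact self-adjoint operator
$$
M(\l)=\re A(\l)+c\,A(\l)^*A(\l),
$$
where $c$ is a large constant. Since $M(\l)$ is a function of $S(\l)$ that vanishes at $1$, its nonzero eigenvalues are determined by the phase shifts.

In the first step we show that, just below an interior eigenvalue, $\langle Mg,g\rangle$ is negative essentially when $H_\l g$ is close to an eigenfunction. In the second we construct such densities $g$ for one obstacle, with a bound on their size. In the third we pass to the other obstacles by the min-max principle.

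\subsection{An energy inequality}
Let $\obst$ be a convex obstacle with $B_r\subset\obst\subset B_R$. Let $\mu>0$, and choose $0<\delta_0<\mu^2/2$ so that no Dirichlet eigenvalue, except possibly $\mu^2$, lies within $2\delta_0$ of $\mu^2$. Let $\cE$ be the eigenspace for $\mu^2$, which may be zero. We consider frequencies
$$
\l^2=\mu^2-\delta,\qquad 0<\delta<\delta_0 .
$$
Norms without a subscript are $L^2$ norms.

\begin{lemma}\label{energy}
There are $c_0$ and $C$, depending only on $d,r,R,\mu,\delta_0$, such that the following hold for $c\ge c_0$.

{\rm(a)} For each $\delta$ there is a linear map $g\mapsto z\in\cE$ such that
$$
C^{-1}\|H_\l g-z\|^2_{H^1(\obst)}\le\langle M(\l)g,g\rangle+\delta\|z\|^2 .
$$

{\rm(b)} There is $C'$, depending also on $\obst$ and $c$ but not on $\delta$, such that for all $g$ and all $u\in\cE$,
$$
\langle M(\l)g,g\rangle\le C'\|H_\l g-u\|^2_{H^1(\obst)}-\tfrac\delta2\|u\|^2 .
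$$
\end{lemma}

\begin{proof}
Let $v=H_\l g$, and let $W$ be the single layer potential of $L^{-1}Eg$. Then $W=v$ in $\obst$. Outside $\obst$, the function $W$ is the outgoing solution with the same boundary values, and its far field pattern is a constant multiple of $Ag$. Green's formula gives
$$
\langle Ag,g\rangle=\int_{B_{2R}}\big(|\nabla W|^2-\l^2|W|^2\big)-\int_{\pa B_{2R}}\overline W\,\pa_rW .
$$
The quantity $b=-\re\int_{\pa B_{2R}}\overline W\pa_rW$ is nonnegative. This follows by expanding in spherical harmonics, since $|H^{(1)}_\alpha(t)|$ decreases in $t>0$ \cite[\S13.74]{Wa}.

Let $h$ be the harmonic function in $\obst$ with the boundary values of $v$, and put $h_j=\langle h,u_j\rangle$. Then
$$
v-h=\sum_j\frac{\l^2h_j}{\l_j^2-\l^2}\,u_j .
$$
Define $z$ to be the sum of the terms with $\l_j=\mu$. In the other terms $|\l_j^2-\l^2|\ge\delta_0$, so
\begin{equation}\label{vz}
\|v-z\|_{H^1(\obst)}\le C\|h\|_{H^1(\obst)} .
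\end{equation}
Let $\widetilde W\in H^1(B_{2R})$ equal $h$ in $\obst$ and $W$ elsewhere. Substituting the series for $v-h$, we obtain
\begin{equation}\label{identity}
\re\langle Ag,g\rangle+\delta\|z\|^2=\int_{B_{2R}}\big(|\nabla\widetilde W|^2-\l^2|\widetilde W|^2\big)+b-\sum_{\l_j\ne\mu}\frac{\l^4|h_j|^2}{\l_j^2-\l^2}.
\end{equation}
The right side is at least $\|\widetilde W\|_{H^1}^2-C_1\|\widetilde W\|^2$, with $C_1$ depending on $\mu$ and $\delta_0$ only. In view of \eqref{vz}, part (a) follows once we find $c_0$ with
\begin{equation}\label{absorb}
C_1\|\widetilde W\|^2\le\tfrac12\|\widetilde W\|^2_{H^1}+c_0\|Ag\|^2 .
\end{equation}

Suppose there is no such $c_0$. Then there are obstacles $\obst_i$, frequencies and functions $\widetilde W_i$ as above, with $H^1$ norm one, $L^2$ norm bounded below, and far field patterns tending to zero. Along a subsequence, the frequencies converge to a positive number, $\obst_i$ converges to a convex body $\obst_\infty$, and $\widetilde W_i$ converges weakly in $H^1$ and strongly in $L^2$ to some $\widetilde W\neq0$.

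Off $\overline\obst_\infty$ the convergence is locally smooth. Green's representation on the sphere $|x|=3R/2$ shows that $\widetilde W$ is an outgoing solution there, with zero far field. By Rellich's lemma and unique continuation it vanishes outside $\obst_\infty$. Thus $\widetilde W$ is a harmonic element of $H^1_0(\obst_\infty)$, and so it vanishes identically. This contradiction proves \eqref{absorb}.

For (b), the exterior Dirichlet problem for the fixed obstacle $\obst$ is well posed, uniformly in our range of $\l$. So $\|h\|_{H^1}^2$, $\|Ag\|^2$ and the right side of \eqref{identity} are all bounded by a constant times $\|v\|^2_{H^{1/2}(\pa\obst)}$. Since $u$ vanishes on $\pa\obst$, they are bounded by a constant times $\|v-u\|^2_{H^1(\obst)}$. By \eqref{vz}, so is $\|z-u\|^2$. Now use $\|z\|^2\ge\frac12\|u\|^2-\|z-u\|^2$ in \eqref{identity}.
\end{proof}

\subsection{Approximation by Herglotz waves}
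The next lemma is a quantitative Runge theorem in the spirit of \cite{RS}. Convexity allows an explicit construction. Its constants depend on the obstacle.

\begin{lemma}\label{jackson}
Let $\obst$, $\mu$ and $\cE$ be as above. For all large integers $n$ there are numbers $\delta_n\ge e^{-n}$ and linear maps $\Phi_n:\cE\to L^2(\Sph)$ such that, with $\l^2=\mu^2-\delta_n$,
$$
\|\Phi_nu\|\le n^{2n}\|u\|,\qquad \|H_\l\Phi_nu-u\|_{H^1(\obst)}\le C\delta_n\|u\| .
$$
Here $\delta_n=O(n^{-N})$ for every $N$. If $\pa\obst$ is analytic, then $\delta_n=O(e^{-an})$ for some $a>0$.
\end{lemma}

\begin{proof}
It suffices to treat the finitely many elements $u$ of a basis. Extend $u$ to a function in $C_c^\infty(\RR^d)$ and put $F=-(\Delta+\mu^2)u$, so that $u=G_\mu*F$. Since $F$ vanishes on $\overline\obst$, we have $|F(y)|\le C_N\rho(y)^N$ for every $N$, where $\rho(y)=\dist(y,\obst)$. If $\pa\obst$ is analytic, $u$ continues analytically across it, and we can arrange that $F=0$ near $\overline\obst$.

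For $y\notin\overline\obst$, let $e$ be the unit vector pointing to $y$ from the nearest point of $\overline\obst$. By convexity $(y-x)\cdot e\ge\rho(y)$ for all $x\in\overline\obst$. For these $x$, the partial Fourier transform gives
$$
G_\mu(x-y)=\frac1{(2\pi)^{d-1}}\int_{e^\perp}e^{i\xi\cdot(x-y)-\tau\,(y-x)\cdot e}\,\frac{d\xi}{2\tau},\qquad\tau=(|\xi|^2-\mu^2)^{1/2},
$$
with $\tau$ negative imaginary for $|\xi|<\mu$. Restrict the integral to $|\xi|\le T$, where $T\ge2\mu$, and integrate against $F(y)$. The result $v_T$ solves $(\Delta+\mu^2)v_T=0$ on all of $\RR^d$, and $|v_T|\le Ce^{CT}$ on $B_{4R}$. For $x\in\overline\obst$, the discarded part of the kernel and its gradient are bounded by
$$
C\int_{|\xi|>T}e^{-\rho(y)|\xi|/2}\,d\xi\le C\rho(y)^{1-d}e^{-\rho(y)T/4}.
$$
Therefore $\|v_T-u\|_{H^1(\obst)}$ is $O(T^{-N})$ for every $N$, and is exponentially small in $T$ in the analytic case.

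Next expand
$$
v_T=\sum_{l\ge0}j_l(\mu|x|)\,Y_l(x/|x|),\qquad j_l(t)=t^{-\nu}J_{l+\nu}(t),
$$
where $Y_l$ is a spherical harmonic of degree $l$. The terms are orthogonal on every ball about the origin. For $t$ in a bounded interval,
$$
j_l(t)=\frac{t^l}{2^{l+\nu}\Gamma(l+\nu+1)}\big(1+O(1/l)\big).
$$
It follows that the $l$th term has norm at most $C2^{-l}e^{CT}$ in $L^2(B_{2R})$, and that $\|Y_l\|\le(Cl+C)^{l+1}e^{CT}$. By the Funk--Hecke formula, the $l$th term is the Herglotz wave whose density is a fixed constant times $i^{-l}Y_l$. So the sum over $l\le n$ equals $H_\mu g$, where
$$
\|g\|\le(Cn)^ne^{CT},\qquad\|H_\mu g-v_T\|_{H^1(B_R)}\le C2^{-n}e^{CT}.
$$
The second bound uses interior elliptic estimates. Take $T$ to be a small fixed multiple of $n$. Then $\|g\|=o(n^{2n})$ and $\|H_\mu g-u\|_{H^1(\obst)}\le\delta_n$, for a sequence $\delta_n\geq e^{-n}$ with the stated decay.

Finally, compose with the dilation $x\mapsto\l x/\mu$, which maps $\obst$ into itself. This turns $H_\mu g$ into the Herglotz wave of frequency $\l$ with density $\kappa(\mu)g/\kappa(\l)$, and it changes $u$ by $O(\delta_n)$ in $H^1(\obst)$.
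\end{proof}

\subsection{Comparison of two obstacles}
Let $\obst,\obst'\in\cI$, both translated so as to contain the origin, and let $\mu>0$. Choose $r,R,\delta_0$ and $c$ so that Lemma~\ref{energy} applies to both. Primes will refer to $\obst'$.

Apply Lemma~\ref{jackson} to $\obst$, and put $\l^2=\mu^2-\delta_n$. For large $n$ and $g=\Phi_nu$, Lemma~\ref{energy}(b) gives $\langle M(\l)g,g\rangle\le-\frac14\delta_n\|u\|^2$. Hence $\Phi_n$ is injective, and on its range
\begin{equation}\label{negative}
\langle M(\l)g,g\rangle\le-\tfrac14\delta_nn^{-4n}\|g\|^2 .
\end{equation}
The operators $M(\l)$ and $M'(\l)$ have the same negative eigenvalues. By the min-max principle, $M'(\l)$ satisfies \eqref{negative} on some subspace $\mathcal G$ of dimension $\dim\cE$. Lemma~\ref{energy}(a), applied to $\obst'$, now gives
\begin{equation}\label{transfer}
C^{-1}\|H_\l g-z\|^2_{H^1(\obst')}+\tfrac14\delta_nn^{-4n}\|g\|^2\le\delta_n\|z\|^2,\qquad g\in\mathcal G .
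\end{equation}
In particular the map $g\mapsto z$ from $\mathcal G$ to $\cE'$ is injective, so $\dim\cE'\ge\dim\cE$. By symmetry the dimensions are equal. Thus $\obst$ and $\obst'$ are isospectral, and $g\mapsto z$ maps $\mathcal G$ \emph{onto} $\cE'$.

We can now make the constants uniform. By Lemma~\ref{radii}, after translations,
\begin{equation}\label{rR}
B_r\subset\obst\subset B_R\qquad\text{for all }\obst\in\cI,
\end{equation}
with fixed $r$ and $R$. Since the spectrum is common to the class, $\delta_0$ and $c$ can be chosen once for all its members. Take $\obst=\obst_0$ above and let $\obst'$ vary. By \eqref{transfer}, for every $u\in\cE'$ with $\|u\|=1$ and every $n\ge n_0$, there is a density $g_n$ with
$$
\|g_n\|\le2n^{2n},\qquad\|H_\l g_n-u\|_{L^2(\obst')}\le C\delta_n^{1/2}.
$$
Here $n_0$, $C$ and $\delta_n$ do not depend on $\obst'$.

In $H_\l g_n$, replace $e^{i\l x\cdot\omega}$ by the first $3n$ terms of its power series. On $B_R$ the error is at most $Cn^{2n}(\mu R)^{3n}/(3n)!\le Ce^{-n}$. We obtain polynomials $p_n$, of degree less than $3n$, with
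$$
\|p_n-u\|_{L^2(\obst')}\le C\delta_n^{1/2}.
$$
Write $u=p_{n_0}+\sum_{n\ge n_0}(p_{n+1}-p_n)$. By Lemma~\ref{markov}, the $n$th term has $C^k(\overline{\obst'})$ norm at most $C_kn^{2k+d}(\delta_n^{1/2}+\delta_{n+1}^{1/2})$, and these numbers are summable. If $\pa\obst_0$ is analytic, the same lemma bounds the $n$th term on the complex $\eta$-neighbourhood of $\obst'$ by $Cn^de^{Cn\sqrt\eta-an/2}$. This is summable for small $\eta$. Theorem~\ref{eig} is proved.

\section{Compactness of isophasal sets}
By Lemma~\ref{even}, the following result contains the theorem of section~\ref{topology}.

\begin{thm}\label{main}
Let $d\ge2$, and let $\cI$ be the set of convex obstacles in $\RR^d$ with the same phase shifts as a given one, $\obst_0$. Then $\cI$ is sequentially compact in the $\CI$ topology.

If $\pa\obst_0$ is real analytic, then so is the boundary of every member of $\cI$. After translations, their radial functions extend holomorphically, with a uniform bound, to a fixed complex neighbourhood of $\Sph$.
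\end{thm}

\subsection{Model domains}
We first describe the possible limits of a rescaled sequence. For an open convex set $D$, let $V(D)$ be the space of real polynomials $p$ such that
$$
\Delta^jp=0\ \text{ on }\pa D\qquad\text{for all }j\ge0 .
$$
Let $V_k(D)$ be the subspace of those of degree at most $k$. Such spaces also arise in the theory of spherical means \cite{AQ}. For smooth $\pa D$, we write $K(x)$ for the largest principal curvature at $x$.

\begin{defn}
A \emph{model} is an open convex set $D\ne\RR^d$ such that:
\begin{enumerate}
\item[(i)] $D$ contains a translate of a nonempty open cone;
\item[(ii)] some harmonic polynomial $P$ is positive in $D$ and satisfies $P=0$, $\nabla P\ne0$ on $\pa D$;
\item[(iii)] $\limsup_{k\to\infty}k^{-d}\dim V_k(D)>0$.
\end{enumerate}
\end{defn}

\begin{prop}\label{liouville}
Every model is a half-space.
\end{prop}

The region $\{x_1x_2>1,\ x_1>0\}$ satisfies (i) and (ii), so (iii) is essential. We prove the proposition in sections \ref{plane} and \ref{higher}. Models will be produced by the following lemma.

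\begin{lemma}\label{limit}
Let $D_i$ be smooth open convex sets with $0\in\pa D_i$ and $K(0)=1$. Suppose that $K\le2$ on $\pa D_i\cap B_{R_i}$, where $R_i\to\infty$. Suppose also that $D_i$ contains the ball of radius $a|y_i|$ about a point $y_i$, where $a>0$ is fixed and $|y_i|\to\infty$. Then a subsequence converges locally to an open convex set $D$ satisfying {\rm(i)}.

Let $P\neq0$ be a harmonic polynomial that is nonnegative in $D$ and zero on $\pa D$. Then {\rm(ii)} holds. If the $2$-jet of $P$ at $0$ is the limit of the $2$-jets of functions vanishing on $\pa D_i$, then $\pa D$ has $K(0)=1$.
\end{lemma}

\begin{proof}
We may assume that $y_i/|y_i|$ converges to the vertical direction. On any fixed ball, for large $i$, the set $D_i$ is the region above the graph of a convex function whose Lipschitz constant is bounded in terms of $a$. The curvature bound then bounds the Hessian of this function. So a subsequence converges to the region above the graph of a convex Lipschitz function of class $C^{1,1}$, and this region satisfies (i).

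The strong maximum principle and Hopf's lemma give (ii). The last assertion holds because the curvature of a regular level set depends continuously on the $2$-jet of its defining function.
\end{proof}

\subsection{The curvature bound}

\begin{prop}\label{curvature}
The principal curvatures of the members of $\cI$ are uniformly bounded.
\end{prop}

\begin{proof}
Suppose not. Choose $\obst_i\in\cI$ satisfying \eqref{rR}, and points $x_i\in\pa\obst_i$ where $K$ is maximal, such that $\ep_i=1/K(x_i)\to0$. Lemma~\ref{limit} applies to $D_i=\ep_i^{-1}(\obst_i-x_i)$. We show that the limit $D$ is a model with $K(0)=1$, contrary to Proposition~\ref{liouville}.

Fix $\Lambda\ge\max(1,\l_1)$, and consider the functions
$$
U(x,t)=\sum_{\l_j\le\Lambda}a_ju_j(x)\cosh(\l_jt),\qquad a_j\in\RR,
$$
formed from the eigenfunctions of $\obst_i$. They are harmonic in the convex cylinder $\obst_i\times\RR$ and vanish on its boundary. They form a space whose dimension $N(\Lambda)$ is the common counting function of the class.

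Let $I(\rho)$ be the integral of $U^2$ over the part of the cylinder within distance $\rho$ of $(x_i,0)$. In a convex domain, Almgren's frequency function centred at a boundary point is nondecreasing \cite{AEK}. This says that the spherical mean of $U^2$, extended by zero, is log-convex as a function of $\log\rho$. Hence so is $I(\rho)$. By orthogonality,
$$
I(3R)\ge2R\sum a_j^2,\qquad I(6R)\le12R\,e^{12R\Lambda}\sum a_j^2 .
$$
Convexity therefore gives
\begin{equation}\label{doubling}
I(\ep_i)\ge2R\Big(\frac{\ep_i}{3R}\Big)^{\gamma}\sum a_j^2,\qquad\gamma=\log_2\big(6e^{12R\Lambda}\big).
\end{equation}

Put $\widehat U(y,t)=U(x_i+\ep_iy,\ep_it)$. Suppose that $\widehat U$ has norm one in $L^2$ of the part of $D_i\times\RR$ inside the unit ball of $\RR^{d+1}$. Then \eqref{doubling} gives $\sum a_j^2\le C_\Lambda\ep_i^{-\gamma}$. Let $k=\lceil\gamma/2\rceil+2$, so that $k\le C\Lambda$ with $C$ independent of $\Lambda$. By Theorem~\ref{eig}, the derivatives of $\widehat U$ of order $k+1$ are $O(\ep_i^{k+1-\gamma/2})$ for $y\in\overline D_i$ and $|t|\le1/\ep_i$.

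Thus, on bounded subsets of the convex set $\overline D_i\times\RR$, the function $\widehat U$ differs by $o(1)$ in $C^2$ from its Taylor polynomial of degree $k$ at the origin. The coefficients of this polynomial are bounded, since the region of integration contains a fixed ball.

Apply this to an orthonormal basis of the functions $\widehat U$, and pass to a subsequence. We obtain $N(\Lambda)$ orthonormal polynomials of degree at most $k$ that are harmonic, even in $t$, and zero on $\pa D\times\RR$. Each has the form
$$
\sum_j\frac{(-1)^jt^{2j}}{(2j)!}\,\Delta^jp(y)
$$
with $p\in V_k(D)$. Hence $\dim V_k(D)\ge N(\Lambda)$. Since $\Lambda$ was arbitrary and $k\le C\Lambda$, Weyl's law gives (iii).

Finally, take $U$ to be a positive multiple of $u_1\cosh(\l_1t)$. Then $\pa_t^2\widehat U=\ep_i^2\l_1^2\widehat U$, so the limit polynomial does not depend on $t$. It is a nonzero harmonic polynomial $P(y)$, nonnegative in $D$ and zero on $\pa D$, and the $2$-jets at the origin converge. Lemma~\ref{limit} gives (ii) and $K(0)=1$.
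\end{proof}

\subsection{Models in the plane}\label{plane}
We begin the proof of Proposition~\ref{liouville} with some remarks valid in all dimensions. Let $D$ be a model, and let $\Gamma$ be the interior of its recession cone, which is the limit of $\ep D$ as $\ep\to0$. If a polynomial vanishes on $\pa D$, its homogeneous part of top degree vanishes on $\pa\Gamma$. Consequently
\begin{equation}\label{graded}
\dim V_k(\Gamma)\ge\dim V_k(D).
\end{equation}
If $P$ has degree $n$, its top part $P_n$ is harmonic, positive in $\Gamma$ and zero on $\pa\Gamma$.

Now let $d=2$, and identify $\RR^2$ with $\CC$. If $n=1$, then $D$ is a half-plane. We assume $n\ge2$ and derive a contradiction. The idea is to compute in two ways how far the curve containing $\pa D$ lies from its asymptotes.

Write $P=\im f$ with $f$ a complex polynomial. After a similarity, we may assume that $f$ is monic with no $z^{n-1}$ term, that $\re f(0)=0$, and that $\Gamma=\{0<\arg z<\pi/n\}$. If $f=z^n$, then $D$ is a sector, which (ii) excludes. So
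$$
f(z)=z^n+az^{n-\ell}+\text{lower order terms},\qquad a\ne0,\quad2\le\ell\le n,
$$
and $a$ is imaginary if $\ell=n$.

The boundary $\pa D$ is a connected analytic curve, so some irreducible real factor $Q$ of $P$ vanishes on it. By B\'ezout's theorem, $Q$ divides every polynomial that vanishes on $\pa D$. Let $Q$ have degree $q$ and homogeneous parts $Q_j$. We regard homogeneous polynomials as functions of the polar angle $\theta$. Since $Q_q$ divides $\im z^n$, it has $q$ simple zeros $\phi_1,\dots,\phi_q$ in $[0,\pi)$, all multiples of $\pi/n$. Since $Q_q$ vanishes on $\pa\Gamma$, we may take $\phi_1=0$ and $\phi_2=\pi/n$.

By the implicit function theorem, each of the curves $P=0$ and $Q=0$ has exactly one branch going to infinity in the direction $\phi_j$. These two branches therefore coincide. From the formula for $f$, the branch is
\begin{equation}\label{branch}
\theta=\phi_j+\rho_j|z|^{-\ell}+O(|z|^{-\ell-1}),\qquad\rho_j=-\frac1n\im\big(ae^{-i\ell\phi_j}\big).
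\end{equation}
If $\rho_1=\rho_2=0$, then $a$ is real and $\ell=n$, which is impossible. So $\sum\rho_j^2>0$.

Substitute \eqref{branch} into $Q=0$. For $m=1,\dots,\ell-1$ in turn, we find that $Q_{q-m}$ vanishes at all $q$ of the $\phi_j$, and hence is zero. The next order gives
\begin{equation}\label{first}
\rho_j=-\frac{Q_{q-\ell}(\phi_j)}{Q_q'(\phi_j)},
\end{equation}
where the prime denotes $d/d\theta$. In particular $\ell\le q$.

The second computation uses (iii). The harmonic polynomials of degree at most $k$ form a space of dimension $2k+1$, so $V(D)$ has an element that is not harmonic. Applying a power of $\Delta$, we find $w\in V(D)$ such that $u=\Delta w$ is harmonic and nonzero.

A homogeneous harmonic polynomial that vanishes on $\pa\Gamma$ is a multiple of some $\im z^{mn}$. Moreover $\im f^m$ vanishes on $\pa D$. By induction on the degree, $u$ is a real linear combination of the $\im f^m$. After multiplying $w$ by a constant, we have, for some $N=mn$,
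$$
u=\im\big(z^N+bz^{N-\ell}\big)+\text{terms of degree less than }N-\ell .
$$
Here $b=ma$ if $\ell<n$, while $b-ma$ is real if $\ell=n$. In both cases $\im(be^{-i\ell\phi_j})=-N\rho_j$.

If $Z$ is harmonic and homogeneous of degree $k$, then $\Delta(|z|^2Z)=4(k+1)Z$. Hence the polynomial $y=w-|z|^2u/(4N+4)$, which vanishes on $\pa D$, has the form
$$
y=\beta|z|^2\im\big(bz^{N-\ell}\big)+h+\text{terms of degree less than }N-\ell+2,
$$
where $h$ is harmonic and $\beta=\frac1{4(N-\ell)+4}-\frac1{4N+4}>0$.

If $\deg h>N-\ell+2$, the top part of $h$ vanishes on $\pa\Gamma$, and we can remove it by subtracting from $y$ a multiple of some $\im f^{m'}$. Repeating this, we may assume that $\deg y\le N-\ell+2$. The part of $y$ of that degree is then
$$
\beta|z|^2\im\big(bz^{N-\ell}\big)+\im\big(b'z^{N-\ell+2}\big)
$$
for some $b'\in\CC$. Since $Q$ divides $y$, this expression vanishes at each $\phi_j$. As $e^{iN\phi_j}=\pm1$, we obtain
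\begin{equation}\label{second}
\rho_j=Y(\phi_j),\qquad Y=\frac1{\beta N}\im\big(b'\,\overline z^{\,\ell-2}\big).
\end{equation}

Multiplying \eqref{first} by \eqref{second} and summing gives
$$
\sum_j\rho_j^2=-\sum_j\operatorname*{Res}_{\theta=\phi_j}\frac{Y(\theta)\,Q_{q-\ell}(\theta)}{Q_q(\theta)} .
$$
The numerator comes from a homogeneous polynomial of degree $q-2$, and the denominator is a constant times $\prod\sin(\theta-\phi_j)$. So the quotient is $\pi$-periodic and tends to zero as $|\im\theta|\to\infty$. The sum of its residues in a period strip is therefore zero. This contradicts $\sum\rho_j^2>0$, and proves Proposition~\ref{liouville} for $d=2$.

\subsection{Models in higher dimensions}\label{higher}
Let $d\ge3$, and assume the proposition in dimension $d-1$. Let $D$ be a model with $0\in\pa D$. We distinguish two cases.

\emph{Case 1: $|x|K(x)$ is unbounded on $\pa D$.} We show that this cannot occur. Choose $y_i\in\pa D$ with $|y_i|K(y_i)\to\infty$. Let $x_i$ maximize
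$$
\big(\tfrac12|y_i|-|x-y_i|\big)K(x)
$$
over the points $x\in\pa D$ with $|x-y_i|\le\frac12|y_i|$, and put $\sigma_i=\frac12|y_i|-|x_i-y_i|$. Then $\sigma_iK(x_i)\to\infty$ and $|x_i|\ge\sigma_i$. Moreover $K\le2K(x_i)$ within distance $\sigma_i/2$ of $x_i$. Thus Lemma~\ref{limit} applies to $D_i=K(x_i)(D-x_i)$, each of which contains $\Gamma$. Let $D'$ be the limit.

The spaces $V_k(D_i)$ all have the dimension of $V_k(D)$. Any limit of them in the Grassmannian lies in $V_k(D')$, so $D'$ satisfies (iii). The rescalings of $P$, multiplied by suitable positive constants, converge along a subsequence to a nonzero polynomial $P'$. By Lemma~\ref{limit}, $D'$ is a model with $K(0)=1$.

We may assume that $x_i/|x_i|\to e$. Then $e\in\overline\Gamma$, so $\overline{D'}$ contains the ray $\RR_+e$. It also contains the opposite ray, which is the limit of the segments from $0$ to $-K(x_i)x_i$. Hence $D'=D''\times\RR e$, with $D''\subset\RR^{d-1}$. Write $t$ for the last coordinate.

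We claim that $D''$ is a model. Property (i) is clear. The leading coefficient of $P'$, as a polynomial in $t$, is harmonic, nonnegative in $D''$ and zero on $\pa D''$. By Hopf's lemma it satisfies (ii). Next, $V(D')$ is invariant under $\pa_t$ and $\Delta$, and hence under $\Delta-\pa_t^2$. So if $\sum t^mp_m\in V(D')$, then each $p_m$ lies in $V(D'')$. This gives $\dim V_k(D')\le(k+1)\dim V_k(D'')$, and (iii) follows. By the inductive hypothesis $D''$ is a half-space, which contradicts $K(0)=1$.

\emph{Case 2: $|x|K(x)$ is bounded on $\pa D$.} Then $\pa\Gamma$ is $C^{1,1}$ away from the origin. By Hopf's lemma $\nabla P_n\ne0$ on $\pa\Gamma\setminus\{0\}$, so this set is an analytic hypersurface. If $\overline\Gamma$ contains a line, then $\pa\Gamma$ is invariant under translation along that line, and so is smooth at the origin too. In that case $\Gamma$ is a half-space, and hence so is $D$.

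It remains to exclude the possibility that $\overline\Gamma$ contains no line. In that case $\Sigma=\Gamma\cap\Sph$ is a convex domain with analytic boundary, whose closure lies in an open hemisphere. We use the theorem of Ivrii \cite{Iv}, \cite[\S29.3]{Ho}:
\begin{quote}
On a compact Riemannian manifold of dimension $m\geq2$ with smooth boundary, if the periodic billiard trajectories have measure zero, then the number of Dirichlet eigenvalues below $\l^2$ is $\alpha_0\l^m-\alpha_1\l^{m-1}+o(\l^{m-1})$ for constants $\alpha_0,\alpha_1$.
\end{quote}
In particular, the multiplicity of $\l^2$ is then $o(\l^{m-1})$.

We verify the hypothesis for $\Sigma$ by Vassiliev's argument for convex analytic billiards (see \cite{SV}). First, $\pa\Sigma$ contains no geodesic arc. Otherwise, being compact and analytic, it would contain a whole great circle. Next, by convexity, a geodesic that enters $\Sigma$ transversally also leaves it transversally. So the billiard map is an analytic map of the open unit ball bundle of $\pa\Sigma$. This bundle is connected, because $d\ge3$. It therefore suffices to show that no power of the billiard map is the identity.

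Let the initial direction at a point $x_0\in\pa\Sigma$ tend to a unit tangent vector $v$. The length of the first chord tends to zero, since otherwise a limiting chord would be a geodesic arc in $\pa\Sigma$. The reflected direction then tends to $v$ as well. Repeating the argument, for any fixed $q$ the first $q$ chords shrink to $x_0$ and their directions tend to $v$. The function $x\cdot v$ is eventually strictly increasing along these chords, so the trajectory does not close after $q$ reflections.

Ivrii's theorem thus applies, with $m=d-1$. A homogeneous harmonic polynomial of degree $k$ that vanishes on $\pa\Gamma$ restricts to a Dirichlet eigenfunction on $\Sigma$ with eigenvalue $k(k+d-2)$. These polynomials therefore form a space of dimension $o(k^{d-2})$. Since $\pa\Gamma$ is a cone, it follows that the kernel of $\Delta:V_k(\Gamma)\to V_{k-2}(\Gamma)$ has dimension $o(k^{d-1})$. Summing over $k$ gives $\dim V_k(\Gamma)=o(k^d)$. This contradicts \eqref{graded} and (iii), and completes the proof of Proposition~\ref{liouville}.

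\subsection{Proof of Theorem~\ref{main}}
Place the members of $\cI$ as in \eqref{rR}. We first show that $|\nabla u_1|$ has a positive lower bound on $\pa\obst$, uniformly over $\cI$. If not, there are $\obst_i\in\cI$ and $x_i\in\pa\obst_i$ such that the gradient of the first eigenfunction at $x_i$ tends to zero. By Proposition~\ref{curvature}, a subsequence of the $\obst_i$ converges to a convex body with $C^{1,1}$ boundary. By Theorem~\ref{eig}, the eigenfunctions converge along a further subsequence to a nonnegative, normalized Dirichlet eigenfunction of the limit. It is $C^1$ up to the boundary, and its gradient vanishes at a boundary point. This contradicts Hopf's lemma.

The radial function of $\obst\in\cI$ satisfies
$$
u_1\big(\varrho(\omega)\omega\big)=0 .
$$
By \eqref{rR}, the radial derivative of $u_1$ on $\pa\obst$ is at least $(r/R)|\nabla u_1|$ in absolute value. Differentiating the equation repeatedly and using Theorem~\ref{eig}, we bound $\varrho$ in every $C^k(\Sph)$, uniformly over $\cI$. Hence every sequence in $\cI$ has a subsequence that converges in $\CI$ to a convex obstacle. If $\pa\obst_0$ is analytic, the holomorphic implicit function theorem and the second part of Theorem~\ref{eig} give the uniform holomorphic extension of $\varrho$.

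It remains to check that the limit $\obst$ of a convergent sequence $\obst_i\in\cI$ belongs to $\cI$. The argument is like the one in \cite{HZ}. Choose diffeomorphisms of $\RR^d$ that take $\obst$ to $\obst_i$, equal the identity outside $B_{2R}$, and converge to the identity in $\CI$. Fix $\l>0$, and use them to pull the exterior Dirichlet problems back to $B_{3R}\setminus\overline\obst$, with the outgoing Dirichlet-to-Neumann condition on $\pa B_{3R}$.

The resulting sesquilinear forms converge in norm to the invertible form of the limiting problem. So the scattered waves converge in $H^1$, together with all their derivatives in the incident direction. The kernels of $A(\l)$ then converge in $\CI(\Sph\times\Sph)$, and the operators converge in trace norm. Therefore $\mathcal D(z,\l)$ is the same for $\obst$ as for the $\obst_i$, and $\obst\in\cI$. \qed

\section{Appendix}

\subsection{Inradius and diameter}

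\begin{lemma}\label{radii}
For a family of Dirichlet isospectral convex obstacles, there are $r,R>0$ such that each member has a translate lying between $B_r$ and $B_R$.
\end{lemma}

\begin{proof}
By John's theorem, after a translation, $\obst$ contains an ellipsoid centred at the origin and lies in its dilate by the factor $d$. If $a$ is the shortest semi-axis, then $\obst$ lies in a slab of width $2da$, so $\l_1\ge\pi/(2da)$. This bounds all the semi-axes from below. The volume of $\obst$ is fixed by Weyl's law, so they are also bounded above.
\end{proof}

\subsection{Polynomials on convex bodies}
The following inequalities are classical. We include the proof because we need their constants to be uniform.

\begin{lemma}\label{markov}
Let $\obst$ be convex, with $B_r\subset\obst\subset B_R$, and let $p$ be a polynomial of degree at most $n$, where $n\ge1$. Then
$$
\|p\|_{C^k(\overline\obst)}\le C_k\,n^{2k+d}\|p\|_{L^2(\obst)} .
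$$
If $\zeta\in\CC^d$ and $\dist(\zeta,\obst)\le\eta\le1$, then
$$
|p(\zeta)|\le C\,n^de^{Cn\sqrt\eta}\|p\|_{L^2(\obst)} .
$$
The constants depend only on $d,r,R$ and $k$.
\end{lemma}

\begin{proof}
Given $x\in\overline\obst$, choose an orthonormal basis $e_j$ with $x=-|x|e_1$. The affine map
$$
t\mapsto x+\frac1d\sum_jt_j(re_j-x)
$$
takes the cube $[0,1]^d$ into $\overline\obst$ and takes $0$ to $x$. Its linear part and the inverse of that part are bounded in terms of $d,r,R$. So it suffices to prove the inequalities for the cube.

There we apply, in each variable in turn, three inequalities for polynomials of degree $n$ on $[0,1]$. These are Nikolskii's inequality $\|p\|_\infty\le(n+1)\|p\|_{L^2}$, Markov's inequality $\|p'\|_\infty\le2n^2\|p\|_\infty$, and Bernstein's inequality $|p(\zeta)|\le e^{Cn\sqrt\eta}\|p\|_\infty$ for $\dist(\zeta,[0,1])\le\eta$.
\end{proof}

\begin{thebibliography}{99}

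\bibitem{AEK} V. Adolfsson, L. Escauriaza and C. Kenig, \emph{Convex domains and unique continuation at the boundary}, Rev. Mat. Iberoamericana 11 (1995), 513--525.

\bibitem{AQ} M. Agranovsky and E. T. Quinto, \emph{Injectivity sets for the Radon transform over circles and complete systems of radial functions}, J. Funct. Anal. 139 (1996), 383--414.

\bibitem{An} M. Anderson, \emph{Remarks on the compactness of isospectral sets in low dimensions}, Duke Math. J. 63 (1991), 699--711.

\bibitem{BPP} R. Brooks, P. Perry and P. Petersen, \emph{Compactness and finiteness theorems for isospectral manifolds}, J. Reine Angew. Math. 426 (1992), 67--89.

\bibitem{Ch} T. J. Christiansen, \emph{A sharp lower bound for a resonance-counting function in even dimensions}, arXiv:1510.04952.

\bibitem{CH} T. J. Christiansen and P. D. Hislop, \emph{Some remarks on resonances in even-dimensional Euclidean scattering}, Trans. Amer. Math. Soc. 368 (2016), 1361--1385.

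\bibitem{DH} K. Datchev and H. Hezari, \emph{Inverse problems in spectral geometry}, arXiv:1108.5755.

\bibitem{Do} H. Donnelly, \emph{Compactness of isospectral potentials}, Trans. Amer. Math. Soc. 357 (2005), 1717--1730.

\bibitem{EP} J.-P. Eckmann and C.-A. Pillet, \emph{Spectral duality for planar billiards}, Comm. Math. Phys. 170 (1995), 283--313.

\bibitem{HZ} A. Hassell and S. Zelditch, \emph{Determinants of Laplacians in exterior domains}, Internat. Math. Res. Notices (1999), 971--1004; arXiv:math/0002023.

\bibitem{HW} P. D. Hislop and R. Wolf, \emph{Compactness of iso-resonant potentials for Schr\"odinger operators in dimensions one and three}, arXiv:1803.02172.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators IV}, Springer, 1985.

\bibitem{Iv} V. Ivrii, \emph{Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary}, Funct. Anal. Appl. 14 (1980), 98--106.

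\bibitem{KG} A. Kirsch and N. Grinberg, \emph{The Factorization Method for Inverse Problems}, Oxford University Press, 2008.

\bibitem{LP} A. Lechleiter and S. Peters, \emph{Analytical characterization and numerical approximation of interior eigenvalues for impenetrable scatterers from far fields}, Inverse Problems 30 (2014), 045006.

\bibitem{Me} R. Melrose, \emph{Isospectral sets of drumheads are compact in $C^\infty$}, MSRI preprint, 1983.

\bibitem{OPS} B. Osgood, R. Phillips and P. Sarnak, \emph{Compact isospectral sets of surfaces}, J. Funct. Anal. 80 (1988), 212--234.

\bibitem{Pl} W. Ple\'sniak, \emph{Markov's inequality and the existence of an extension operator for $C^\infty$ functions}, J. Approx. Theory 61 (1990), 106--117.

\bibitem{RS} A. R\"uland and M. Salo, \emph{Quantitative Runge approximation and inverse problems}, Int. Math. Res. Not. (2019), 6216--6234.

\bibitem{SV} Yu. Safarov and D. Vassiliev, \emph{The Asymptotic Distribution of Eigenvalues of Partial Differential Operators}, Amer. Math. Soc., 1997.

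\bibitem{Wa} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem{Zh} J. Zhou, \emph{Boundary analyticity and the Dirichlet spectrum of strictly convex plane domains}, arXiv:2612.42616.

\end{thebibliography}
\end{document}
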